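\documentclass[article,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\Cp}{\mathsf{C}}
\newcommand{\m}{\mathcal}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\begin{document}
\title{The Rate of Convergence of the Expected Distortion in Joint Source-Channel Coding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how fast the least expected distortion in sending a memoryless source over a memoryless channel approaches Shannon's limit. For all finite alphabets and all channels with positive transition probabilities, we show that the answer is governed by uncoded transmission. If the best code built from bounded-degree maps has total excess distortion $u_n$ at blocklength $n$, then the best unrestricted code has total excess distortion of order $\sqrt{u_n\log u_n}$, unless both are polylogarithmic in $n$. Thus the gap per letter is $\Theta(\sqrt{\log n/n})$ exactly when uncoded transmission stays bounded away from the limit. We deduce that for every rational $\alpha\in(1/2,1)$ some source-channel pair has gap $\Theta(n^{-\alpha}\sqrt{\log n})$, and that no algorithm can find the rate of convergence of a given pair.
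\end{abstract}

\section{Introduction}

The speed at which finite codes approach the limits of information theory is known in many single-user problems, and the answers come from a short list. For memoryless models the backoff is usually of order $1/\sqrt n$, as in channel coding~\cite{ppv}, or of order $\log n/n$, as in lossy compression~\cite{zyw}. Joint source-channel coding (JSCC) under expected distortion has resisted such a classification. This paper characterizes the order of its backoff, and shows that here no short list exists.

Let $S=(S_1,\ldots,S_m)$ be i.i.d. with law $P$, and let $W$ be a memoryless channel of capacity $\Cp$. A code consists of an encoder $f:\m S^m\to\m X^n$ and a decoder $g:\m Y^n\to\hat{\m S}^m$. The input $X=f(S)$ produces the output $Y$, and the reconstruction is judged by an additive distortion measure $d$. All alphabets are finite, and the ratio $\rho=n/m$ is a fixed rational number. The least distortion per letter tends to $D^*_\infty$, the distortion-rate function at rate $\rho\Cp$. We study the gap
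\begin{align}
\Delta_n^*\triangleq\min_{f,g}\frac1m\EE\, d(S,g(Y))-D_\infty^*. \label{eq:gap}
\end{align}

For the probability of excess distortion, the second-order term is known~\cite{wik,kv}. For~\eqref{eq:gap}, the available results concern special pairs. The gap vanishes under the matching conditions of Gastpar, Rimoldi and Vetterli~\cite{grv}, and it is $O(\log n/n)$ for a noiseless channel~\cite{zyw}. The closest work is that of Kochman, Ordentlich and Polyanskiy~\cite{kop}. They proved that $\Delta^*_n=\Omega(n^{-1/2})$ for a binary symmetric source and channel with $\rho>1$. They also observed that separation gives $O(\sqrt{\log n/n})$, and asked for the true order.

A general answer has to interpolate between matched and unmatched pairs. We find that the right parameter is the loss of the best \emph{local} code, in which every letter interacts with boundedly many others. Coding replaces this loss by its square root, up to a logarithmic factor that we determine. This settles the binary question of~\cite{kop} as a special case. More importantly, it applies to pairs that can be matched only approximately, by local maps of growing blocklength. Such pairs exist, and their matching conditions can express any tiling problem. As a result all rational exponents between $1/2$ and $1$ occur, and the question ``to code, or not to code'' of~\cite{grv} is undecidable for block codes. Tilings have previously been used to prove undecidability for information inequalities~\cite{li} and for spectral gaps~\cite{cpw}.

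Our approach is to determine the structure of an arbitrary good code. We show that its decoder is close to a local one, which may depend on the source but can nearly be inferred from the output. In this sense every good code is a hybrid digital-analog code, of the kind studied in~\cite{mp,mlk}. The main difficulty is that the error of the approximation must be proportional to the redundancy of the code, with no loss of a power of $n$.

The paper is organized as follows. Section~\ref{sec:results} states the results and outlines the converse. Section~\ref{sec:local} treats local codes and achievability. Sections~\ref{sec:decoder} and~\ref{sec:output} establish the structure theorem, and Section~\ref{sec:main} derives the main result from it. Section~\ref{sec:tilings} constructs source-channel pairs from tilings, and Section~\ref{sec:discuss} discusses what remains open.

\section{Main Results and Main Technical Contribution}
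\label{sec:results}

Throughout, $P$ has full support, $d$ is real-valued, and logarithms are natural. We assume that
\begin{align}
W(y|x)>0\ \text{ for all }x,y,\qquad \EE\min_{\hat s}d(S_1,\hat s)<D_\infty^*<\min_{\hat s}\EE\, d(S_1,\hat s).\label{eq:assume}
\end{align}
The second condition excludes the two endpoints of the distortion-rate curve.

\begin{definition}
A map between product spaces is \emph{$K$-local} if each output coordinate depends on at most $K$ input coordinates, and each input coordinate affects at most $K$ output coordinates. A code is $K$-local if $f$ and $g$ are. Let $\Delta_n^{(K)}$ be the minimum in~\eqref{eq:gap} over $K$-local codes, and put
\[ r_n\triangleq m\Delta_n^*,\qquad u_n\triangleq m\Delta_n^{(K)}. \]
\end{definition}

Our main result is the following square-root law.

\begin{theorem}\label{thm:main}
There is an absolute constant $A$ with the following property. For every $(P,d,W,\rho)$ satisfying~\eqref{eq:assume} there is a $K_0$ such that, for each fixed $K\ge K_0$, some constants $c,C>0$ and all large $n$,
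\begin{align}
r_n&\le C\sqrt{u_n\log(2+u_n)},\label{eq:upper}\\
r_n&\ge c\sqrt{u_n\log u_n}\qquad\text{whenever }u_n\ge\log^An.\label{eq:lower}
\end{align}
\end{theorem}

Codes can be concatenated, so $u_n$ is subadditive and $\Delta_n^{(K)}$ converges.

\begin{corollary}\label{cor:dich}
If $\lim_n\Delta_n^{(K)}>0$ then $\Delta_n^*=\Theta(\sqrt{\log n/n})$, and otherwise $\Delta_n^*=o(\sqrt{\log n/n})$. The first case holds for a binary symmetric source and channel with Hamming distortion, for every $\rho\ne1$ for which~\eqref{eq:assume} holds.
\end{corollary}

The next two theorems show how varied the second case is. Call a pair \emph{rational} if $\rho=1$, $P$ is uniform, $W$ has positive rational entries, $d(s,\hat s)=-\log B(s|\hat s)$ for a positive rational stochastic matrix $B$, and~\eqref{eq:assume} holds.

\begin{theorem}\label{thm:exp}
For every rational $\alpha\in(1/2,1)$ there is a rational pair with $\Delta_n^*=\Theta(n^{-\alpha}\sqrt{\log n})$.
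\end{theorem}

\begin{theorem}\label{thm:undec}
No algorithm distinguishes the rational pairs with $\Delta_n^*=0$ for some $n$ from those with $\Delta_n^*=\Theta(\sqrt{\log n/n})$, even under the promise that one of the two cases holds.
\end{theorem}

\subsection{Outline of the Converse}

Let $Q$ be the capacity-achieving output law, and let $\kappa(x)=\Cp-D(W(\cdot|x)\|Q)\ge0$. By the dual form of the rate-distortion function~\cite{csiszar}, there are $\lambda>0$ and a function $\jmath$ with $\EE\jmath(S_1)-\lambda D^*_\infty=\rho\Cp$ such that
\[ B(s|\hat s)\triangleq P(s)e^{\jmath(s)-\lambda d(s,\hat s)+\kappa(\hat s)} \]
is a stochastic matrix for suitable $\kappa(\hat s)\ge0$. After deleting redundant letters, the rows of $W$ are distinct, and so are those of $B$. We extend $P,Q,W,B$ to vectors multiplicatively and $\kappa$ additively. Every code defines two joint laws and their log-ratio,
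\[ \pi(s,y)=P(s)W(y|f(s)),\qquad\tilde\pi(s,y)=Q(y)B(s|g(y)),\qquad L=\log(\pi/\tilde\pi). \]
The true law is $\pi$. Substituting the definitions gives a quantitative form of the conditions in~\cite{grv}:
\begin{align}
\red(f,g)\triangleq\lambda\big(\EE\, d(S,g(Y))-mD^*_\infty\big)=D(\pi\|\tilde\pi)+\EE\kappa(X)+\EE\kappa(g(Y)).\label{eq:red}
\end{align}
Put $r=1+\red(f,g)$ and split $L=F+G$, where
\[ F(y)=\log\frac{\pi(y)}{Q(y)},\qquad G(s,y)=\log\frac{\pi(s|y)}{B(s|g(y))}. \]
Both have expectation between $0$ and $r-1$, and $\EE e^{-F(Y)}=1$.

For any decoder $v$, let $L_v$ be the function $L$ of the code $(f,v)$. A \emph{replica} $S^\dagger$ is a second sample from $\pi(\cdot|Y)$, independent of everything else given $Y$. We write $d_H$ for Hamming distance, and regard a decoder as the vector of its $m$ coordinate functions. The symbol $\tO(r)$ denotes a quantity bounded by a constant times $r$ times an absolute power of $\log n$.

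\begin{theorem}\label{thm:structure}
There is a $K_0$ such that for every code one can choose a $K_0$-local decoder $V$, as a function of $S$, for which
\begin{align}
\EE\, d_H(g(Y),V(Y))&=\tO(r),\label{eq:S1}\\
\EE\, d_H(V,V^\dagger)+H(V|Y)&=\tO(r),\label{eq:S2}\\
\EE\,\Var\big(F(Y)-L_V(S,Y)\,\big|\,S\big)&=\tO(r).\label{eq:S3}
\end{align}
Here $V^\dagger$ is the decoder chosen for a replica.
\end{theorem}

Given $S$, the function $L_V(S,\cdot)$ is a sum of local terms. We show that it depends on $\Omega(u_n)$ outputs, since otherwise $V$ would yield a local code better than the best one. It therefore has Gaussian fluctuations of size $\Omega(\sqrt{u_n})$, and by~\eqref{eq:S3} so does $F$. But $F$ is almost never much below zero. This forces $\EE F=\Omega(\sqrt{u_n\log u_n})$.

\subsection{Conventions and Standard Facts}

The constants $c,C$ and those in $\lesssim,\asymp,O(\cdot)$ depend only on the pair and on $K$, and $n$ is large. We write $\|\cdot\|$ for total variation and $|\cdot|$ for the Euclidean norm. Divergences between conditional laws are averaged over the conditioning. We use the following facts; see~\cite{blm} for the first two and~\cite{ag,rag} for the third.

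\begin{enumerate}
\item[(F1)] $\EE_\mu\phi\le D(\mu\|\nu)+\log\EE_\nu e^\phi$. Consequently,
\[ D(\mu\|\nu)+D(\mu\|\nu')+\EE_\mu\phi\ge-2\log\textstyle\sum\sqrt{\nu\nu'e^{-\phi}}. \]
If $\nu$ is a product law and $\phi$ depends on $k$ coordinates with bounded differences, then $|\EE_\mu\phi-\EE_\nu\phi|\lesssim\sqrt{kD(\mu\|\nu)}$.
\item[(F2)] If $\nu$ is a product law, then $D(\mu\|\nu)\le\sum_jD(\mu_{j|-j}\|\nu_j)$. If each coordinate lies in at most $K$ of the sets $N_j$, then $\sum_jD(\mu_{N_j}\|\nu_{N_j})\le KD(\mu\|\nu)$.
\item[(F3)] The contraction coefficient for divergence of a product channel, at a product input law, is the largest coefficient of its factors. It is at most $1-c$ if all transition probabilities of the factors are at least $c$.
\item[(F4)] (Fano) If a vector of length $O(n)$ over an alphabet of size $n^{O(1)}$ can be guessed from $T$ with $k$ errors on average, then its entropy given $T$ is $O((k+1)\log n)$.
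\end{enumerate}

\section{Local Codes and the Upper Bound}
\label{sec:local}

\subsection{The Defects of a Local Code}

A source or channel coordinate is a \emph{defect} of a local code if $L$ depends on it. We also count as defects the $j$ with $\kappa(f_j(\cdot))\not\equiv0$ and the $i$ with $\kappa(g_i(\cdot))\not\equiv0$. Two coordinates are \emph{adjacent} if they occur in a common factor $W(y_j|f_j(s))$ or $B(s_i|g_i(y))$. This graph has bounded degree.

\begin{lemma}\label{lem:defects}
If a $K$-local code has $b$ defects, then $\red(f,g)\asymp b$. Moreover, every law $\mu$ of $(S,Y)$ satisfies
\begin{align}
D(\mu\|\pi)+D(\mu\|\tilde\pi)+\EE_\mu[\kappa(f(S))+\kappa(g(Y))]\gtrsim b.\label{eq:defects}
\end{align}
\end{lemma}

\begin{proof}
The function $L$ has bounded differences and is nonpositive somewhere. Hence $L\lesssim b$, and $\red(f,g)\lesssim b$.

Choose $\Omega(b)$ defects at mutual distance at least $4$, and condition on all coordinates outside their closed neighborhoods. Both $\pi$ and $\tilde\pi$ become products over these neighborhoods. On each neighborhood, either the two factors differ, or the $\kappa$-term of its center is not identically zero. So each neighborhood contributes a positive amount to the bound in (F1). There are finitely many possible local situations, so this amount is at least $c$. This proves~\eqref{eq:defects}, and $\mu=\pi$ gives $\red(f,g)\gtrsim b$.
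\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dich}]
Given Theorem~\ref{thm:main}, only the binary claim needs proof. Let $W$ have crossover probability $\delta<1/2$; then $B$ is symmetric with crossover probability $D^*_\infty\neq\delta$. Suppose $j$ is not a defect, and let $y'$ be $y$ with bit $j$ flipped. Then for all $s$,
\[ \frac{W(y_j|f_j(s))}{W(y'_j|f_j(s))}=\frac{B(s|g(y))}{B(s|g(y'))}. \]
The left side takes values in $\{\frac{\delta}{1-\delta},\frac{1-\delta}{\delta}\}$. This forces $d_H(g(y),g(y'))=1$ and $D^*_\infty=\delta$, a contradiction. So every $j$ is a defect, and $u_n\asymp n$.
\end{proof}

\subsection{Repairing the Defects}

We prove~\eqref{eq:upper} by simulating the defective part of a local code digitally. We use rejection sampling, as in~\cite{hjmr}. Suppose that $\iota=\log(P_{Y|T}(Y|T)/\nu(Y))$ exceeds $t\ge0$ with probability at most $1/u$. The terminals share $\lceil ue^t\rceil$ samples from $\nu$. The encoder, knowing $T$, accepts each with probability $e^{\iota-t}1\{\iota\le t\}$ and selects the first one accepted. With $p=\Pr(\iota\le t|T)$, it fails with probability at most $e^{-up}$, and otherwise obtains the law $P_{Y|T}$ conditioned on $\iota\le t$. The average error in total variation is $O(1/u)$.

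\begin{proof}[Proof of~\eqref{eq:upper}]
Take an optimal $K$-local code and write $u=u_n$. Since $r_n\le u$, we may assume that $u$ is large. Let $D_i$ be the expected distortion of letter $i$. By locality these numbers lie in a fixed finite set.

Start with a set $I$ of $\Theta(u)$ source coordinates containing all source defects. Then $\sum_{i\notin I}(D_i-D_\infty^*)=O(u)$. Moving $O(u)$ more indices of the appropriate sign into $I$ makes this sum $O(1)$. Let $J$ consist of the channel defects and of all outputs read by some $g_i$ with $i\in I$. Then $|J|=O(u)$.

Since $L$ depends only on $(s_I,y_J)$, summing $\pi=e^L\tilde\pi$ over the other coordinates gives $\pi(s_I,y_J)=e^LQ(y_J)B(s_I|g_I(y))$. Therefore
\[ \iota\triangleq\log\frac{W(Y_J|X_J)}{\pi(Y_J|S_I)}=\log\frac{W(Y_J|X_J)}{Q(Y_J)}-\log\frac{B(S_I|g_I(Y))}{P(S_I)}-L. \]
This is a function with bounded differences of $O(u)$ independent source and noise variables. By McDiarmid's inequality it exceeds $\EE\iota+C\sqrt{u\log u}$ with probability at most $1/u$. Expanding $L$, and using $\kappa=0$ outside $I$ and $J$, we get
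\[ \EE\iota=\sum_{i\notin I}\big(\rho\Cp-\lambda(D_i-D^*_\infty)\big)-(n-|J|)\Cp=|J|\Cp-|I|\rho\Cp+O(1). \]

The terminals share a dummy vector $\tilde S_I\sim P$. The encoder computes $X=f(\tilde S_I,S_{I^c})$ and transmits $X_{J^c}$. It selects a simulated output $\tilde Y_J$ for $X_J$ by rejection sampling from $\pi(\cdot|\tilde S_I)$. The index takes $\EE\iota+O(\sqrt{u\log u})$ nats. A random channel code on the uses in $J$ carries $|J|\Cp-O(\sqrt{u\log u})$ nats with error probability $O(1/u)$. This leaves $|I|\rho\Cp-O(\sqrt{u\log u})$ nats for the true letters $S_I$. These suffice to simulate the optimal test channel, again by rejection sampling, on all but $O(\sqrt{u\log u})$ of those letters.

For $i\notin I$ the decoder outputs $g_i(\tilde Y_J,Y_{J^c})$. Failures have probability $O(1/u)$ and affect $O(u)$ letters. The total expected distortion is thus
\[ \sum_{i\notin I}D_i+|I|D^*_\infty+O(\sqrt{u\log u})=mD^*_\infty+O(\sqrt{u\log u}). \]
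Some realization of the shared and private randomness does at least as well.
\end{proof}

\section{Good Decoders Are Conditionally Local}
\label{sec:decoder}

In this section we prove~\eqref{eq:S1} and~\eqref{eq:S2}. Let $\theta(\hat s)\in\RR^{\m S}$ be the vector $\log B(\cdot|\hat s)$, shifted so that its entries sum to zero. Put $\theta_i(y)=\theta(g_i(y))$. We will show that, given $S$, the functions $\theta_i$ are nearly additive in $y$. An additive function with a fixed finite range depends on boundedly many variables.

\subsection{A Slightly Better Output}

Let $\tau=\log^{-3}n$. Let $\mathsf N$ be the channel that replaces a letter by a uniform one with probability $\tau$. Since $W>0$, it is the cascade of a channel $W_1$, whose entries are bounded below, and $\mathsf N$. This gives a Markov chain $S-Z-Y$.

Let $p_i$ be the law of $S_i$ given $(S_{<i},Z)$. For a random variable $T$, let $q_i^T$ be the law on $\m S$ proportional to $\exp\EE[\theta_i(Y)|Z,T]$. We write $q_i$ when $T$ is constant.

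\begin{lemma}\label{lem:stab}
There is an $\epsilon\asymp\tau\log n$ such that, whenever $S-Z-(Y,T)$ is a Markov chain and $\eta\ge\epsilon$,
\[ \sum_i\Pr\big(\|p_i-q_i^T\|\ge\eta\big)\le\frac{r+I(T;Y|Z)}{\eta^2}. \]
\end{lemma}

\begin{proof}
Let $p_i'=q_i^T$ if $\|p_i-q_i^T\|\ge\epsilon$, and $p_i'=p_i$ otherwise. Produce $S_i'$ from $S_i$ by a maximal coupling of $p_i$ and $p'_i$, using fresh randomness. Then $\EE\, d_H(S,S')=\sum_i\EE\|p_i-p_i'\|$. Define two conditional laws for $Z$:
\[ \Pi(z|s,y)=\frac{\mathsf N(y|z)W_1(z|f(s))}{W(y|f(s))},\qquad
\hat\Pi(z|s',y)=\frac{\mathsf N(y|z)\sum_sn^{-2d_H(s,s')}W_1(z|f(s))}{\sum_sn^{-2d_H(s,s')}W(y|f(s))}. \]
Below they are evaluated at $(Z,S,Y)$ and $(Z,S',Y)$. Put $B_i=B(\cdot|g_i(Y))$. We have $H(S|Z,Y)=\sum_i\EE H(p_i)$. Conditioning also on $(S_{<i},T)$ shows that $H(S'|Z,Y)\ge\sum_i\EE H(p_i')$. Hence
\begin{align*}
\EE G=D(P_{SZ|Y}\|B\Pi)&=\sum_i\EE D(p_i\|B_i)-H(Z|Y)-\EE\log\Pi,\\
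0\le D(P_{S'Z|Y}\|B\hat\Pi)&\le\sum_i\EE D(p_i'\|B_i)-H(Z|Y)-\EE\log\hat\Pi.
\end{align*}
Averaging over $Y$ given $(S,Z,T)$ turns $D(p\|B_i)$ into $D(p\|q_i^T)$ plus a term that does not depend on $p$. Subtracting and applying Pinsker's inequality,
\begin{align}
2\sum_i\EE\|p_i-p_i'\|^2\le\EE G+\EE\log(\Pi/\hat\Pi).\label{eq:pinsker}
\end{align}

To bound the last term, put $\Lambda_s=W_1(Z|f(s))/W_1(Z|X)$ and $\delta_s=d_H(f(s),X)$. Let $w_s\propto n^{-2d_H(s,S')}\Lambda_s$ be probability weights. Let $\EE'$ denote an average over $Y\sim\mathsf N(\cdot|Z)$ with $(S,S',Z)$ fixed. Letter by letter,
\[ \EE'\,\frac{W(Y|f(s))}{W(Y|X)}\le\Lambda_se^{C\tau\delta_s}. \]
Let $c_0>0$ be a lower bound on the Bhattacharyya distance between distinct rows of $W_1$. By Jensen's inequality,
\[ \EE'[\Pi/\hat\Pi]\le\sum_sw_se^{C\tau\delta_s}\le\Big(\sum_sw_se^{c_0\delta_s}\Big)^{C\tau/c_0}. \]
Keeping only the term $s=S$ in the normalization of $w$ gives $w_s\le\sqrt{w_s}\le n^{2d_H(S,S')-d_H(s,S)}\sqrt{\Lambda_s}$. So the last sum is at most $n^{2d_H(S,S')}\,\Xi$, where
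\[ \Xi=\sum_sn^{-d_H(s,S)}\sqrt{\Lambda_s}\,e^{c_0\delta_s},\qquad\EE\,\Xi\le(1+|\m S|/n)^m=O(1). \]
Since $I(Y;S,S'|Z)\le I(Y;T|Z)$, fact (F1) yields
\[ \EE\log(\Pi/\hat\Pi)\le I(T;Y|Z)+\epsilon\,\EE\, d_H(S,S')+O(\tau),\qquad\epsilon\triangleq(2C/c_0)\,\tau\log n. \]
Insert this in~\eqref{eq:pinsker}. Each $\|p_i-p_i'\|$ is zero or at least $\epsilon$, so $\sum_i\EE\|p_i-p_i'\|^2\le r+I(T;Y|Z)$. Markov's inequality completes the proof.
\end{proof}

\subsection{An Additivity Test}

Given $Z$, let $Y^1,Y^2,Y^3$ be i.i.d. $\mathsf N(\cdot|Z)$ and independent of $S$. Obtain $(\tilde Y^1,\tilde Y^2)$ by swapping $Y^1_j$ and $Y^2_j$ with probability $1/2$, independently for each $j$. Define $h=(h_i)$ and $\Sigma=(\Sigma_i)$ by
\[ h_i=\theta_i(Y^1)+\theta_i(Y^2)-\theta_i(\tilde Y^1)-\theta_i(\tilde Y^2),\qquad\Sigma_i=\sum_{l=1}^3\theta_i(Y^l). \]
Let $M_j$ be the multiset $\{Y_j^1,Y_j^2,Y_j^3\}$, and let $\m Z=(Z,M)$. We measure additivity by the entropy of $\Sigma$ given $\m Z$, in the spirit of entropic sumset theory~\cite{tao}.

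\begin{lemma}\label{lem:h}
$\EE|h|^2=\tO(r)$.
\end{lemma}

\begin{proof}
We prove three inequalities:
\begin{align}
\EE|h|^2&\lesssim r+H(h|Z),\label{eq:h1}\\
H(h|Z)&\lesssim\log(1/\tau)\,H(\Sigma|\m Z),\label{eq:h2}\\
H(\Sigma|\m Z)&\lesssim\big(r/\epsilon^2+\epsilon\,\EE|h|^2\big)\log n.\label{eq:h3}
\end{align}
They imply the lemma, because $\epsilon\log(1/\tau)\log n\to0$.

\emph{Proof of~\eqref{eq:h1}.} If $h_i\ne0$ then $|h_i|\ge c$. We have $h_i=\EE[h_i|Z,h]$ and $\EE[h_i|Z]=0$. So in this case conditioning on $h$ moves the mean of one of the four terms of $h_i$ by at least $c/4$. With that output in the role of $Y$, we get $\|q_i^h-q_i\|\ge c'$. Apply Lemma~\ref{lem:stab} with $\eta=c'/2$, both for $T=h$ and for constant $T$.

\emph{Proof of~\eqref{eq:h2}.} The triple $(\tilde Y^1,\tilde Y^2,Y^3)$ has the same multisets and the same conditional law as $(Y^1,Y^2,Y^3)$. The vector $h$ is the difference of the two values of $\Sigma$. Thus $H(h|\m Z)\le2H(\Sigma|\m Z)$.

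Given $Z$, the vector $h$ is a function of the independent variables $U_j=(Y_j^1,Y_j^2,\text{swap bit})$. For any density $\varphi$ of $U_j$,
\[ \Ent\,\varphi-\Ent\,\EE[\varphi|M_j]=\EE\,\Ent(\varphi|M_j)\ge\EE\,\Var(\sqrt\varphi\,|M_j)\ge\tfrac13\Var\sqrt\varphi\gtrsim\frac{\Ent\,\varphi}{\log(1/\tau)}. \]
The first inequality compares divergence with Hellinger distance. The second is Hoeffding's bound: symmetrizing a function of two out of three i.i.d. variables multiplies its variance by at most $2/3$~\cite{hoeffding}. The third is the inequality $\Ent\,\varphi\lesssim\log(1/p_*)\Var\sqrt\varphi$ for a law with least atom $p_*$~\cite{dsc}; here $p_*\gtrsim\tau^2$. By (F3), $I(h;M|Z)\le(1-c/\log(1/\tau))H(h|Z)$, and~\eqref{eq:h2} follows.

\emph{Proof of~\eqref{eq:h3}.} Write $\mathbf Y=(Y^1,Y^2,Y^3)$. We construct a copy $S^*$ of $S$ that is correlated with $\mathbf Y$. As in posterior matching~\cite{sf}, each letter is tilted by an innovation, which preserves the marginal law. Given $S^*_{<i}$, evaluate $p_i$ at $(S^*_{<i},Z)$ and put
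\[ \psi_i=\Sigma_i-\EE[\Sigma_i|\m Z,S^*_{<i}]. \]
Draw $S_i^*=a$ with probability $p_i(a)\big(1+\beta(\psi_i(a)-\langle p_i,\psi_i\rangle)\big)$, where $\beta\le1/6$ is a small constant. Since $\psi_i$ is conditionally centered, $(S^*,\m Z)$ has the law of $(S,\m Z)$. Bounding divergence by $\chi^2$,
\[ k\triangleq I(S^*;\mathbf Y|Z)=I(S^*;\mathbf Y|\m Z)\le\beta^2\sigma,\qquad\sigma\triangleq\sum_i\EE\,\Var_{p_i}(\psi_i). \]

For any law $\mu$ we have $\EE_\mu L\ge-D(\mu\|\pi)$. Hence $\EE L(S^*,Y^l)\ge-k$, whereas $\EE L(S,Y^l)\le r$. Now $\sum_lL(s,Y^l)+\sum_i\Sigma_i(s_i)$ is a function of $(s,M)$ plus a function of $\mathbf Y$. It has the same mean for $s=S$ and for $s=S^*$. Writing $\bar\Sigma_i=\EE[\Sigma_i|\m Z]$, we obtain
\begin{align}
3r+3k\ge\sum_i\EE[\Sigma_i(S_i^*)-\Sigma_i(S_i)]=\beta\sigma+\sum_i\EE\langle p_i-q_i,\Sigma_i-\bar\Sigma_i\rangle.\label{eq:gain}
\end{align}
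The equality uses $\EE\Sigma_i(S_i^*)=\beta\EE\Var_{p_i}(\psi_i)+\EE\langle p_i,\Sigma_i\rangle$ and $\EE\Sigma_i(S_i)=\EE\langle p_i,\bar\Sigma_i\rangle$, together with the fact that $q_i$ is a function of $Z$.

By Lemma~\ref{lem:stab}, $\|p_i-q_i\|<\epsilon$ except for at most $r/\epsilon^2$ indices on average. Since $\Sigma_i$ has a fixed finite range, $\EE|\Sigma_i-\bar\Sigma_i|\lesssim\EE|\Sigma_i-\bar\Sigma_i|^2$. The additive part of $\theta_i$ under $\mathsf N(\cdot|Z)$ contributes a function of $\m Z$ to $\Sigma_i$. So Lemma~\ref{lem:swap} in Appendix~\ref{app:aux} gives $\EE|\Sigma_i-\bar\Sigma_i|^2\le\frac32\EE|h_i|^2$. Thus~\eqref{eq:gain} implies
\[ k\le\sigma\lesssim r/\epsilon^2+\epsilon\,\EE|h|^2. \]
For the non-exceptional indices $p_i$ is bounded below, so $\Var_{p_i}(\psi_i)\gtrsim|\psi_i|^2$. Hence $\sum_i\EE|\psi_i|^2$ obeys the same bound as $\sigma$. Rounding $\EE[\Sigma_i|\m Z,S^*_{<i}]$ guesses $\Sigma$ with $O(\sum_i\EE|\psi_i|^2)$ errors on average. Finally $H(\Sigma|\m Z)\le k+H(\Sigma|\m Z,S^*)$, and (F4) gives~\eqref{eq:h3}.
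\end{proof}

\subsection{Derivation of~\eqref{eq:S1} and~\eqref{eq:S2}}

Given $S$, the pairs $(Y_j^1,Y_j^2)$ are independent. Their transition probabilities are at least $\tau/|\m Y|$, so their maximal correlation is at most $1-\tau$. Apply Lemmas~\ref{lem:swap} and~\ref{lem:fkn} of Appendix~\ref{app:aux} to each $\theta_i$ under $W(\cdot|f(S))$. We obtain functions $V_i$, determined by $S$ and reading at most $K_1$ outputs each, with
\[ \EE\, d_H(g(Y),V(Y))\lesssim\tau^{-2}\EE|h|^2=\tO(r). \]

Any such $V$ satisfies~\eqref{eq:S2}. Indeed, given $(S,S^\dagger)$, the law of $Y$ is proportional to $W(y|f(S))W(y|f(S^\dagger))/\pi(y)$. Changing one letter changes this by a bounded factor. So every pattern on $2K_1$ coordinates has conditional probability at least $c$, and
\[ \EE\, d_H(V,V^\dagger)\lesssim\EE\, d_H(V(Y),V^\dagger(Y))\le2\,\EE\, d_H(g(Y),V(Y)). \]
Then $H(V|Y)\le H(V|V^\dagger)=\tO(r)$ by (F4). It also follows that
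\begin{align}
D\big(P_{S|Y,V}\|B(\cdot|V(Y))\big)=\EE G+H(V|Y)+\EE\log\frac{B(S|g(Y))}{B(S|V(Y))}=\tO(r).\label{eq:post}
\end{align}

It remains to bound the number of readers of each output. Let $J$ be the set of outputs read by more than $K_2$ of the $V_i$, and let $I$ be the set of their readers. Then $|J|\le K_1|I|/K_2$. Obtain $Y'$ from $Y$ by resampling $Y_J$ given $S$. Conditioning also on $Y'$ adds at most $\EE|J|\log|\m Y|$ to~\eqref{eq:post}, and $Y,Y'$ play symmetric roles. Applying (F1) to $B(\cdot|V(Y))$ and $B(\cdot|V(Y'))$,
\[ \EE|I|\lesssim\EE\, d_H(V(Y),V(Y'))\lesssim\tO(r)+\EE|I|/K_2, \]
with constants independent of $K_2$. For a large constant $K_2$ this gives $\EE|I|=\tO(r)$. Replace $V_i$ by a constant for $i\in I$. The new $V$ is $K_0$-local with $K_0=\max(K_1,K_2)$. It satisfies~\eqref{eq:S1}, and therefore~\eqref{eq:S2} and~\eqref{eq:post}.

\section{The Output Distribution of a Good Code}
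\label{sec:output}

We now prove~\eqref{eq:S3}. For channel codes, the mean of $F$ was studied in~\cite{pv}. Here we need its increments.

Call an output $j$ \emph{active} if $L_V(S,\cdot)$ depends on $y_j$, and let $b=b(S)$ be the number of active outputs. From now on the variable $V$ also records $b$. This adds $O(\log n)$ to $H(V|Y)$ and to~\eqref{eq:post}. Let $N_j$ be the set of $i$ such that $V_i$ reads $y_j$. Write $y^{j\to a}$ for $y$ with letter $j$ replaced by $a$. Define a law on $\m Y$ by
\[ \Gamma_j(a)\propto\frac{W(a|X_j)}{B(S|V(Y^{j\to a}))}\propto Q(a)\,e^{L_V(S,Y^{j\to a})}. \]
It is a function of $(S,Y_{-j})$ with values in a fixed finite set of positive laws. It equals $Q$ when $j$ is inactive. Our goal is to show that $\Gamma_j$ is close to $P_{Y_j|Y_{-j}}$.

\subsection{Revealing Part of the Source}

We first reveal a random part of the source, a device familiar from~\cite{montanari,rt}. Let $\m A$ be an independent, uniformly random set of source coordinates, and put $\m G_j=(V,\m A\setminus N_j,S_{\m A\setminus N_j},Y_{-j})$.

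\begin{lemma}\label{lem:pin}
$\sum_j\EE\|\Gamma_j-P_{Y_j|\m G_j}\|^2=\tO(r)$.
\end{lemma}

\begin{proof}
Fix $V$ and $\m A$, and let $J=\{j:N_j\subset\m A\}$. The law $B(s_{\m A^c}|V_{\m A^c}(y))$ does not depend on $y_J$. Since the outputs are independent given $S$,
\[ \sum_{j\in J}I(S;Y_j|S_{\m A},Y_{-j})\le I(S;Y_J|S_{\m A},Y_{J^c})\le D\big(P_{S|Y}\|B(\cdot|V(Y))\big). \]
By (F2), the same divergence, multiplied by $K_0$, bounds the sum of $D(P_{S_{N_j}|S_{\m A},Y}\|B(\cdot|V_{N_j}(Y)))$ over the $j$ with $N_j\cap\m A=\emptyset$. Given $V$, each of the events $N_j\subset\m A$ and $N_j\cap\m A=\emptyset$ has probability at least $2^{-K_0}$, independently of $(\m G_j,S,Y)$. Averaging and using~\eqref{eq:post},
\[ \sum_jD\big(W(\cdot|X_j)\|P_{Y_j|\m G_j,S_{N_j}}\big)+\sum_jD\big(P_{S_{N_j}|\m G_j,Y_j}\|B(\cdot|V_{N_j}(Y))\big)=\tO(r). \]
Each value of $Y_j$ has probability at least $\min W$ given $\m G_j$, so the second sum controls all these values at once. By Bayes' rule,
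\[ P(Y_j=a|\m G_j)\propto\frac{P(Y_j=a|\m G_j,S_{N_j})}{P(S_{N_j}|\m G_j,Y_j=a)}. \]
Replacing the numerator and the denominator by $W$ and $B$ gives $\Gamma_j$. These reference values are bounded below, so Pinsker's inequality proves the lemma.
\end{proof}

\subsection{Agreement of Replicas}

Revealing source letters could in principle turn an undecodable message into a decodable one. The next lemma rules this out. A dagger marks quantities computed from $S^\dagger$ in place of $S$.

\begin{lemma}\label{lem:replica}
$\sum_j\Pr(\Gamma_j\ne\Gamma_j^\dagger)=\tO(r)$.
\end{lemma}

\begin{proof}
Let $J_0$ be an independent, uniformly random set of outputs, and let $\Omega=(\m A,J_0)$. Let $J$ be the set of $j\in J_0$ such that $N_j\cap\m A=\emptyset$ and no reader of $j$ reads another element of $J_0$. Each $j$ lies in $J$ with probability at least $c$ over $\Omega$. The sets $N_j$, $j\in J$, are disjoint. The variable $U=(V,(\Gamma_j)_{j\in J})$ is a function of $(\Omega,S,Y_{J_0^c})$.

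By Lemma~\ref{lem:pin}, rounding and (F4), $H(U|\Omega,V,S_{\m A},Y)=\tO(r)$. With~\eqref{eq:post} this gives
\begin{align}
D\big(P_{S_{\m A^c}|\Omega,U,S_{\m A},Y}\|B(\cdot|V_{\m A^c}(Y))\big)=\tO(r).\label{eq:postU}
\end{align}

Condition on $(\Omega,U,S_{\m A},Y_{J^c})$. Let $\mu$ be the law of $(S_{\m A^c},Y_J)$, and let $\mu_0=B(s_{\m A^c}|V_{\m A^c}(y))\prod_{j\in J}\Gamma_j(y_j)$. Under both laws, given the source, the $Y_j$ are independent with laws
\[ w_j(a|s)\propto\Gamma_j(a)\,B(s|V(Y^{j\to a})), \]
because $w_j(\cdot|S)=W(\cdot|X_j)$. Under $\mu_0$ the blocks $S_{N_j}$ are independent. So (F3) gives $D(\mu_Y\|\mu_{0,Y})\le(1-c)D(\mu\|\mu_0)$. Expand the right side by the chain rule, use~\eqref{eq:postU}, and drop $S_{\m A}$ by convexity. We get
\begin{align}
D\Big(P_{Y_J|\Omega,U,Y_{J^c}}\Big\|\prod_{j\in J}\Gamma_j\Big)=\tO(r).\label{eq:outU}
\end{align}

Now apply~\eqref{eq:outU} to the replica. Given $(\Omega,U^\dagger,Y)$, the source has law $\pi(\cdot|Y)$. Its divergence from $B(\cdot|V^\dagger(Y))$ is $\tO(r)$ by~\eqref{eq:S1}. Adding the two bounds and using the chain rule in the other order,
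\[ D\Big(P_{Y_{J^\dagger}|S,\Omega,U^\dagger,Y_{(J^\dagger)^c}}\Big\|\prod_{j\in J^\dagger}w_j^\dagger(\cdot|S)\Big)=\tO(r). \]
Let $\beta_j$ be the Bhattacharyya distance between $W(\cdot|X_j)$ and $w_j^\dagger(\cdot|S)$. By (F1),
\begin{align}
\EE\sum_{j\in J^\dagger}\Big[\frac12\log\frac{W(Y_j|X_j)}{w_j^\dagger(Y_j|S)}+\beta_j\Big]\le\tO(r).\label{eq:test}
\end{align}

The terms of this sum are bounded. By~\eqref{eq:S2}, on average only $\tO(r)$ outputs are read by a coordinate function in which $V$ and $V^\dagger$ differ. For the other outputs, $j\in J$ if and only if $j\in J^\dagger$. Let $\m J$ be the set of those other $j\in J$ for which $\Gamma_j\ne\Gamma_j^\dagger$. Terms with $\Gamma_j=\Gamma_j^\dagger$ vanish, and $\beta_j\ge c$ on $\m J$. So~\eqref{eq:test} becomes
\[ c\,\EE|\m J|+\tfrac12\EE\Psi(S)\le\tO(r),\qquad\Psi(s)\triangleq\sum_{j\in\m J}\log\frac{w_j(Y_j|s)}{w_j^\dagger(Y_j|s)}. \]
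The function $\Psi$ is determined by $(\Omega,U,U^\dagger,Y)$. It depends on $O(|\m J|)$ letters of $s_{\m A^c}$, on which $V$ and $V^\dagger$ agree. Its mean under $B(\cdot|V(Y))$ changes sign when $U$ and $U^\dagger$ are exchanged, so this mean has expectation zero. Conditioning on $U^\dagger$ does not affect~\eqref{eq:postU}. By (F1) and Cauchy--Schwarz, $|\EE\Psi(S)|^2\le\EE|\m J|\cdot\tO(r)$. Hence $\EE|\m J|=\tO(r)$. Since $\Gamma_j$ and $\Gamma_j^\dagger$ do not depend on $\Omega$, the lemma follows.
\end{proof}

\begin{proof}[Proof of~\eqref{eq:S3}]
Lemma~\ref{lem:replica} gives $\sum_j\EE\Var(\Gamma_j|Y)=\tO(r)$. Recall that $\Gamma_j$ is a function of $(S,Y_{-j})$, and note that $\pi(s|y_{-j})\lesssim\pi(s|y)$. So the same bound holds with $Y_{-j}$ in place of $Y$. Since $P_{Y_j|Y_{-j}}=\EE[P_{Y_j|\m G_j}|Y_{-j}]$, Lemma~\ref{lem:pin} now yields
\[ \sum_j\EE\|\Gamma_j-P_{Y_j|Y_{-j}}\|^2=\tO(r). \]
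As a function of $y_j$, the difference $F-L_V$ equals $\log(P_{Y_j|Y_{-j}}/\Gamma_j)$ up to a constant. Both laws are bounded below. The Efron--Stein inequality, applied given $S$, proves~\eqref{eq:S3}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:main}

It remains to prove~\eqref{eq:lower}. We first show that many outputs are active.

\begin{lemma}\label{lem:active}
With probability at least $1/2$, we have $b(S)\ge cu_n-\tO(r)$.
\end{lemma}

\begin{proof}
Fix a value $v$ of $V$ and an output word $y$. Let $f_{v,j}(s)$ be the input letter $x$ with $W(a|x)\propto Q(a)B(s|v(y^{j\to a}))$, or a fixed letter if there is none. Then $(f_v,v)$ is $K_0$-local. On the event $V=v$ we have $f_{v,j}(S)=X_j$ for all inactive $j$.

Let $\pi_v,\tilde\pi_v$ be the two laws of this code, and let $\mu$ be the law of $(S,Y)$ given $V=v$. We bound each term of~\eqref{eq:defects} by $O(b)+e(v)$. Here $e$ denotes a nonnegative function, varying from line to line, with $\EE e(V)=\tO(r)$.

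By (F2), convexity and Lemma~\ref{lem:pin},
\[ D(\mu_Y\|Q)\lesssim\sum_j\EE\big[\|P_{Y_j|\m G_j}-Q\|^2\,\big|\,V=v\big]\le O(b)+e(v). \]
Together with~\eqref{eq:post}, this bounds $D(\mu\|\tilde\pi_v)$. Next, $D(\mu\|\pi_v)\le-\log\Pr(V=v)+O(b)$, and Bayes' rule gives
\[ -\log\Pr(V=v)=D(\mu_Y\|Q)-\EE_\mu F(Y)-\EE_\mu\log\Pr(V=v|Y). \]
The last two terms are at most $e(v)$, because $\EE e^{-F}=1$ and $H(V|Y)=\tO(r)$. Finally, the $\kappa$-terms are at most $O(b)+e(v)$ by~\eqref{eq:red} and~\eqref{eq:S1}.

Lemma~\ref{lem:defects} now gives $u_n\lesssim\red(f_v,v)\lesssim b+e(v)$ for every $v$. Apply Markov's inequality to $e(V)$.
\end{proof}

Take an optimal code, and let $u=u_n\ge\log^An$. We may assume that $r\le\sqrt{u\log u}$. For a large absolute constant $A$, all the $\tO(r)$ terms above are then $O(u^{0.6})$. In particular $b\ge cu$ with probability at least $1/2$.

Join two outputs if some $V_i$ reads both. When $b\ge cu$, choose $k=\lfloor c'u\rfloor$ active outputs at mutual distance at least $4$, as a function of $S$. Let $J$ be the union of their closed neighborhoods. Otherwise let $J=\emptyset$. Put $\m K=(S,Y_{J^c})$.

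Given $\m K$ with $b\ge cu$, the variable $L_V$ is a constant plus $k$ independent bounded terms, each of variance at least $c$. Let $\sigma^2\asymp k$ be its variance. By the Berry--Esseen theorem,
\begin{align}
\Pr\Big(L_V-\EE[L_V|\m K]\le-\tfrac12\sigma\sqrt{\log k}\ \Big|\ \m K\Big)>k^{-1/6}.\label{eq:tail}
\end{align}

Put $\Upsilon=F-L_V$. Call an outcome \emph{bad} if $F<-\sqrt k$ or $|\Upsilon-\EE[\Upsilon|\m K]|>\sqrt k$. By $\EE e^{-F}=1$ and~\eqref{eq:S3}, bad outcomes have probability $O(k^{-0.4})$. So their conditional probability is below $k^{-1/6}$, except on a set of values of $\m K$ of probability $o(1)$. For each remaining value with $b\ge cu$, some outcome in~\eqref{eq:tail} is not bad. At that outcome,
\[ \EE[F|\m K]=F-\big(L_V-\EE[L_V|\m K]\big)-\big(\Upsilon-\EE[\Upsilon|\m K]\big)\ge\tfrac12\sigma\sqrt{\log k}-2\sqrt k. \]
This holds with probability at least $1/3$, and the negative part of $F$ has mean at most $1$. Hence $\lambda r_n\ge\EE F\gtrsim\sqrt{u\log u}$, which completes the proof of Theorem~\ref{thm:main}.

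\section{Source-Channel Pairs from Tilings}
\label{sec:tilings}

By Theorem~\ref{thm:main} and Lemma~\ref{lem:defects}, the rate of convergence is set by the least number of defects of a local code. We now show that this number can imitate any tiling problem.

\begin{definition}\label{def:tiling}
A \emph{tiling system} has three ingredients, all finite and nonempty:
\begin{itemize}
\item a set of directions $\delta$, each paired with an opposite $\bar\delta\neq\delta$;
\item a set of relators $R=(\delta_0,\delta_1,\delta_2,\delta_3)$, with $\delta_{k+1}\ne\bar\delta_k$ for $k\in\ZZ_4$;
\item a set of tiles $t$, each assigning a color $t(\delta)$ to every direction.
\end{itemize}
A \emph{configuration} on $n$ sites consists of a tile $t_v$ at every site and of permutations $\sigma_\delta$ with $\sigma_{\bar\delta}=\sigma_\delta^{-1}$. An \emph{error} is a pair $(v,\delta)$ with $t_v(\delta)\ne t_{\sigma_\delta v}(\bar\delta)$, or a pair $(v,R)$ such that the walk from $v$ along $R$ does not close. Let $e_n$ be the least number of errors on $n$ sites.
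\end{definition}

\begin{proposition}\label{prop:compile}
From a tiling system one can compute a rational pair such that $e_{2n}\lesssim u_n\lesssim e_n$ for every sufficiently large fixed $K$.
\end{proposition}

\subsection{The Construction}

A \emph{corner} is a pair $(R,k)$ with $k\in\ZZ_4$. It has two \emph{half-sides} $\eta=(R,k,\pm)$. The half-side $(R,k,+)$ has direction $\delta_k$. Its partner $\bar\eta=(R,k+1,-)$ has direction $\bar\delta_k$. Put $\varepsilon_\eta=1$ for $(R,0,+)$ and its partner, and $\varepsilon_\eta=0$ otherwise.

We take $\m S=\m Y$. A letter $(a,w,z)$ consists of one bit of $a$ for each corner, two bits $w_\eta$ for each half-side, and a residue $z_{\delta,\gamma}\in\ZZ_M$ for each direction $\delta$ and color $\gamma$. We write $a_\eta$ for the bit at the corner of $\eta$. Primes mark the components of source letters.

Assign distinct prime numbers $\ell=\ell(\delta,\gamma,a,a')\ge5$ to all such quadruples. Let $M_0=\max\ell^2$ and $M=7M_0$. Let $\omega_\ell$ be a function on $\ZZ_M$ that takes the value $\ell$ at $0$, the value $1/\ell$ at $\ell^2$ points, the value $2$ at $M_0-(\ell-1)^2$ points, the value $1/2$ at four times as many points, and the value $1$ elsewhere. Then
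\begin{align}
\sum\omega_\ell=M-M_0,\qquad\sum\omega_\ell\log\omega_\ell=0\qquad\text{for every }\ell.\label{eq:omega}
\end{align}
For letters $y$ and $s$, define
\begin{align*}
\varphi_\eta(y,s)&=\begin{cases}1,&a_\eta+a'_{\bar\eta}=\varepsilon_\eta\pmod 2,\\ 3^{-1/2}\cdot\frac94\cdot3^{-d_H(w_\eta,w'_{\bar\eta})},&\text{otherwise},\end{cases}\\
\Phi_{\delta,\gamma}(y,s)&=\omega_{\ell(\delta,\gamma,a,a')}\big(z_{\delta,\gamma}+z'_{\bar\delta,\gamma}\big)\prod_{\eta\text{ of direction }\delta}\varphi_\eta(y,s).
\end{align*}
An input $x=(t,(s^\delta)_\delta)$ consists of a tile and one letter per direction, and so does a reproduction $\hat s=(t,(y^\delta)_\delta)$. Set
\[ W(y|x)=\frac1{\zeta(x)}\prod_\delta\Phi_{\delta,t(\delta)}(y,s^\delta),\qquad B(s|\hat s)=\frac1{\zeta(\hat s)}\prod_\delta\Phi_{\bar\delta,t(\delta)}(y^\delta,s), \]
where $\zeta$ normalizes. The source is uniform, $d=-\log B$, and $\rho=1$.

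We compute the properties of $W$; those of $B$ are the same by symmetry. Each half-side asks its corner bit to take the value that makes $\varphi_\eta=1$. After averaging over $w$, a refused request has weight $3^{-1/2}$, and by~\eqref{eq:omega} the sum over $z$ is constant. So the corner bits are independent given $x$. If the two requests at a corner agree, its total weight is $4/3$ and the bit obeys them with probability $3/4$. If they conflict, the weight is $2/\sqrt3$ and the bit is uniform. Thus
\begin{align}
\zeta(x)=\zeta_0\,(\sqrt3/2)^{\#\{\text{corners in conflict}\}}.\label{eq:zeta}
\end{align}
Given $a$, the pair $w_\eta$ is uniform if the request of $\eta$ is obeyed. Otherwise it is $w'_{\bar\eta}$ passed through a binary symmetric channel of crossover probability $1/4$. In particular $W$ is rational.

Let $C_0$ be the capacity of that binary channel. The entropy of a corner bit and its four $w$-bits falls short of the maximum by $2C_0$ in a conflict. It falls short by $C_0+\frac14\cdot4C_0=2C_0$ otherwise. Together with~\eqref{eq:omega}, this shows that all rows of $W$ have the same entropy $H_0$.

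A uniform input gives a uniform output, since different half-sides read different components of $x$; here we use $\delta_{k+1}\ne\bar\delta_k$. So $Q$ is uniform and $\Cp=\log|\m Y|-H_0>0$. Likewise, $B$ with a uniform reproduction is a test channel of rate $\Cp$ and distortion $H_0$. It meets the lower bound $\log|\m S|-D$ on the rate-distortion function, and it has full support. Hence~\eqref{eq:assume} holds, and in~\eqref{eq:red} we may take this $B$, with $\lambda=1$ and $\kappa\equiv0$.

\subsection{Proof of Proposition~\ref{prop:compile}}

\emph{From configurations to codes.} Given a configuration with $e$ errors, put
\[ f_v(s)=(t_v,(s_{\sigma_\delta v})_\delta),\qquad g_v(y)=(t_v,(y_{\sigma_\delta v})_\delta). \]
In $\pi/\tilde\pi$ the factors $\Phi$ cancel wherever colors match. On a closed walk along $R$, two opposite corners read the same two bits, and exactly one of them has a half-side with $\varepsilon_\eta=1$. So exactly one of them is in conflict. By~\eqref{eq:zeta} the normalizers cancel too, up to $O(e)$ bounded factors. Hence $|L|\lesssim e$ and $u_n\lesssim e_n$.

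\emph{From codes to configurations.} Take a $K$-local code with $b$ defects. The sites will be its $2n$ source and channel coordinates. It suffices to define tiles and maps $\sigma_\delta$, without errors, at all sites farther than a constant distance from the defects. Any completion then has $O(b)$ errors, and Lemma~\ref{lem:defects} applies. All coordinates below are of this kind. For every prime, its exponent in the rational number $e^L$ does not depend on them.

Say that $x=(t,(s^\delta))$ \emph{shows} $(\gamma,\alpha')$ in direction $\delta$ if $t(\delta)=\gamma$ and $s^\delta$ has corner bits $\alpha'$. Fix $\ell=\ell(\delta,\gamma,\alpha,\alpha')$, and let $\nu$ be its exponent in $\omega_\ell$. Let $E_j(s,y_j)$ and $E_i'(s_i,y)$ be its exponents in the products of $\Phi$'s that define $W(y_j|f_j(s))$ and $B(s_i|g_i(y))$. The function $E_j(s,\cdot)$ vanishes unless $f_j(s)$ shows $(\gamma,\alpha')$ in direction $\delta$. In that case it is $1\{a=\alpha\}\,\nu(z_{\delta,\gamma}+\text{const})$, whose sum over $y_j$ is a fixed nonzero number.

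By~\eqref{eq:zeta}, $\sum_jE_j-\sum_iE_i'$ does not depend on $y_j$. Fix $y_{-j}$, and let $y^0$ be $y$ with $y_j$ replaced by a letter whose corner bits differ from $\alpha$. Then
\begin{align}
E_j(s,y_j)=\sum_i\big[E'_i(s_i,y)-E'_i(s_i,y^0)\big].\label{eq:val}
\end{align}
The $i$th summand vanishes unless $s_i$ has corner bits $\alpha'$. So each summand can be isolated, and is itself a possible value of $E_j(s,\cdot)$. Summing over $y_j$ shows that two nonzero values cannot add up to another one. Hence at most one index $i$ contributes.

The event that $f_j(s)$ shows $(\gamma,\alpha')$ in direction $\delta$, if nonempty, therefore depends on one letter $s_i$, and implies that $s_i$ has corner bits $\alpha'$. As $(\gamma,\alpha')$ varies, these events partition $\m S^n$. Nonempty events on different letters would intersect, so $i$ is always the same. Call it $\sigma_\delta j$. Thus $f_j(s)$ always shows the true corner bits of $s_{\sigma_\delta j}$. The symmetric argument defines $\sigma_\delta$ on source coordinates.

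Let $i=\sigma_\delta j$, and suppose that $f_j(s)$ shows the color $\gamma$ in direction $\delta$. Choose the component $z_{\delta,\gamma}$ of $y_j$ so that $E_j(s,y_j)=1$ for the relevant prime. By~\eqref{eq:val}, $E'_i$ depends on $y_j$, so $\sigma_{\bar\delta}i=j$. Then $E'_i(s_i,y^0)=0$ and $E'_i(s_i,y)=1$, so $g_i(y)$ shows $\gamma$ in direction $\bar\delta$. If $f_j$ could show two colors in direction $\delta$, we could make both choices in the same $y_j$, and $g_i(y)$ would show both colors. So $f_j$ has a constant tile. By symmetry so does $g_i$, and their colors match.

It remains to close the walks. Average the exponent of $3$ in $e^L$ over uniform $y$, and expand the result in characters of $s$. Write $\chi_k(i)=\pm1$ for the sign of the corner bit $(R,k)$ of $s_i$. Products of two such signs come only from the normalizers $\zeta(f_j(s))$, because each $\varphi_\eta$ involves one corner bit of the source. By~\eqref{eq:zeta}, the corner $(R,0)$ of $j$ contributes
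\[ \pm\tfrac14\chi_1(i)\chi_3(i'),\qquad i=\sigma_{\delta_0}j,\quad i'=\sigma_{\bar\delta_3}j. \]
This term must cancel, since $i$ is not a defect. The only other such term containing $\chi_1(i)$ comes from the corner $(R,2)$ of $j'=\sigma_{\delta_1}i$. It is a multiple of $\chi_1(i)\chi_3(\sigma_{\delta_2}j')$. Hence $\sigma_{\delta_2}j'=i'$, and the walk from $j$ along $R$ closes. Walks from source coordinates close by symmetry. This proves the proposition.

\subsection{Proofs of Theorems~\ref{thm:exp} and~\ref{thm:undec}}

The following proposition is proved in Appendix~\ref{app:power}.

\begin{proposition}\label{prop:power}
Let $p\ge3$ be odd, let $q\ge2$, and put $\beta=\log q^2/\log(pq^2)$. There is a tiling system with $e_n\asymp n^\beta$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Powers of $3$ for $p$ and $q$ give every rational $\beta\in(0,1)$. Take $\beta=2-2\alpha$. Propositions~\ref{prop:compile} and~\ref{prop:power} give $u_n\asymp n^\beta$. By Theorem~\ref{thm:main}, $\Delta_n^*\asymp n^{\beta/2-1}\sqrt{\log n}$.
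\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undec}]
Gurevich and Koryakov~\cite{gk} proved that no algorithm separates the sets of Wang tiles that tile the plane periodically from those that do not tile it at all. A set of Wang tiles is a tiling system with four directions and the commutator as its relator. A periodic tiling gives a torus with $e_n=0$, and then $\Delta_n^*=0$. If there is no tiling, then by compactness some finite square cannot be tiled. Every site of every configuration is then within bounded distance of an error. So $e_n\asymp n$, and $\Delta_n^*\asymp\sqrt{\log n/n}$.
\end{proof}

\section{Discussion: The Remaining Cases}
\label{sec:discuss}

Theorem~\ref{thm:main} has a simple reading. About $u_n$ letters cannot be matched and have to be sent digitally. The digital part suffers from the threshold effect discussed in~\cite{kop}, and must back off by about $\sqrt{\log u_n}$ standard deviations. No other scheme does better in order of magnitude.

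Three matters are left open. First, we do not determine the leading constant, nor the exact order when $u_n$ is unbounded but polylogarithmic. Second, the converse uses the positivity of $W$ throughout. It does not cover the erasure channel, and the result of~\cite{zyw} for noiseless channels indicates that a law for channels with zeros must take a different form. Third, the alphabets in Section~\ref{sec:tilings} are very large. It would be interesting to know the smallest alphabets for which an exponent strictly between $1/2$ and $1$ occurs.

\appendices

\section{Auxiliary Lemmas}
\label{app:aux}

For a vector-valued function $\phi$ of independent variables, let $\NL(\phi)$ be its least mean-square distance from a sum of functions of one variable.

\begin{lemma}\label{lem:swap}
Let $(Y_j^1,Y_j^2)$ be independent pairs. Suppose that each pair is conditionally i.i.d. given some variable, and has maximal correlation at most $1-a$. Obtain $(\tilde Y^1,\tilde Y^2)$ by independent fair swaps. Then
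\[ \EE|\phi(Y^1)+\phi(Y^2)-\phi(\tilde Y^1)-\phi(\tilde Y^2)|^2\ge2a^2\,\NL(\phi). \]
\end{lemma}

\begin{proof}
The transition operator of each pair is self-adjoint, with eigenvalues in $[0,1-a]$ on centered functions. Products of eigenfunctions diagonalize the quadratic form on the left. Consider a product whose nonconstant factors are indexed by $T$ and have eigenvalues $\lambda_j$. Write $\lambda_U=\prod_{j\in U}\lambda_j$, and let $U$ be a uniform subset of $T$. Expanding the square gives the eigenvalue
\[ 4+4\lambda_T-8\,\EE\lambda_U=4\,\EE(1-\lambda_U)(1-\lambda_{T\setminus U}). \]
If $|T|\ge2$, both sets are nonempty with probability at least $1/2$, so this is at least $2a^2$.
\end{proof}

The next lemma is a version of the Friedgut--Kalai--Naor theorem~\cite{fkn}.

\begin{lemma}\label{lem:fkn}
Let $\phi$ take values in a fixed finite set, and let its variables be independent with all atoms bounded below. There is a function $\phi_0$ of at most $K_1=O(1)$ variables, with values in the same set, such that $\Pr(\phi\ne\phi_0)\lesssim\NL(\phi)$.
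\end{lemma}

\begin{proof}
Let $\delta=\NL(\phi)$, and let $\eta$ be a small constant. We may assume $\delta<\eta/4$, since otherwise any constant $\phi_0$ works. Let $\EE\phi+\sum_ja_j$ be the best additive approximation, with centered $a_j$. The set $J=\{j:\EE|a_j|^2\ge\eta\}$ has bounded size.

Take $J'\subset J^c$ with $v=\sum_{j\in J'}\EE|a_j|^2\le2\eta$, and resample the variables in $J'$. Let $\xi$ be the change in the additive approximation. Then $\EE|\xi|^2=2v$, and $\EE|\xi|^4\lesssim v^2$ because the atoms are bounded below. The change in $\phi$ is within mean-square distance $4\delta$ of $\xi$. It is either zero or of norm at least some $\gamma>0$. Splitting according to whether $|\xi|\le\gamma/2$ gives $2v\le4\delta+Cv^2$. For small $\eta$ this implies $v\le4\delta<\eta$.

If the total weight of $J^c$ exceeded $2\eta$, we could choose $J'$ with $\eta\le v\le2\eta$, a contradiction. So this weight is at most $4\delta$. Thus $\phi$ is within mean-square distance $5\delta$ of a function of the variables in $J$. Round that function to the nearest admissible value.
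\end{proof}

\section{Proof of Proposition~\ref{prop:power}}
\label{app:power}

We may use longer relators of even length, and finitely many labels subject to rules of bounded radius. Indeed, a relator is shortened by naming a word of length three as a new direction. A rule is enforced by tiles that list the labels in a ball, with colors that record the overlaps of neighboring balls. These reductions to Definition~\ref{def:tiling} change $e_n$ by constant factors.

We use the expanders of Margulis, Gabber and Galil, in the form given in~\cite{lee}. Consider the four maps of $\ZZ_N^2$ that send $(x,y)$ to
\begin{align}
(x+1,y),\qquad(x,y+1),\qquad(x+y,y),\qquad(x,x+y).\label{eq:mgg}
\end{align}
In the graph they define, every set $U$ of at most $N^2/2$ vertices has at least $c|U|$ boundary edges, with $c>0$ independent of $N$.

\emph{The system.} The directions are $\sigma,\mu,T_1,\ldots,T_4$ and their opposites. The relators express $\mu\sigma=\sigma^p\mu$ and $\mu T_l=T_l\mu$. A label consists of a flag ``leaf'', a pair of base-$q$ digits, and four carry bits. A \emph{child} is the image under $\mu$ of a non-leaf. The rules at a site $v$ are as follows.
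\begin{enumerate}
\item The sites $v,\sigma v,T_1v,\ldots,T_4v$ are all leaves or all non-leaves.
\item Exactly one of $v,\sigma v,\ldots,\sigma^{p-1}v$ is a child.
\item The digits of $T_lv$ and the $l$th carry of $v$ result from the digits of $v$ by one step of base-$q$ addition for the $l$th map in~\eqref{eq:mgg}. If $v$ is not a leaf, the incoming carry is the $l$th carry of $\mu v$. At a leaf it is $1$ for $l\le2$ and $0$ for $l\ge3$.
\end{enumerate}
The \emph{height} of $v$ is the least $k$ such that $\mu^kv$ is a leaf. Its \emph{address} is the element of $\ZZ_{q^{k+1}}^2$ whose digits are read at $\mu^kv,\ldots,\mu v,v$, least significant first.

\emph{Upper bound.} Let $N=p^k-1$, and take the sites $(x,\xi)\in\{1,\ldots,N\}\times\ZZ_{q^k}^2$. Let $\sigma$ and $\mu$ send $x$ to $x+1$ and $px$ modulo $N$, and let the $T_l$ act on $\xi$ by~\eqref{eq:mgg}. A site is a leaf if $px>N$. A site of height $j$ carries the $j$th digits of $\xi$ and the corresponding carries. The relators and rule 3 hold everywhere, and rules 1 and 2 fail for $O(1)$ values of $x$. So there are $O(q^{2k})$ errors on $(p^k-1)q^{2k}$ sites. A greedy decomposition of any $n$ uses $O(1)$ copies of each size and leaves $O(1)$ sites. Hence $e_n\lesssim n^\beta$.

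\emph{Lower bound.} Take a configuration with $e$ errors. Let $H_k$ be the set of sites of height $k$. Let $\partial_k$ be the number of $v\in H_k$ with $\sigma v\notin H_k$, and let $b_k$ be the number of sites of $H_k$ within a suitable constant distance of an error. Then $\sum_kb_k\lesssim e$ and $\partial_0\le b_0$.

Suppose that $v$ is counted by $\partial_{k+1}$ but not by $b_{k+1}$. Then $\mu v\in H_k$ and $\sigma^p\mu v=\mu\sigma v\notin H_k$. So one of $\mu v,\ldots,\sigma^{p-1}\mu v$ is counted by $\partial_k$. By rule 2 these segments are disjoint for different $v$. Hence $\partial_{k+1}\le\partial_k+b_{k+1}$, and $\partial_k\lesssim e$ for all $k$.

The map $\mu$ is a bijection from $H_{k+1}$ onto the children in $H_k$. Summing rule 2 over $H_k$ gives $p|H_{k+1}|=|H_k|+O(e)$. Summing it over all sites shows that there are $n/p+O(e)$ non-leaves. Therefore, uniformly in $k$,
\begin{align}
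|H_k|=(1-1/p)\,np^{-k}+O(e).\label{eq:levels}
\end{align}

Let $k$ be the least integer with $np^{-k}\le q^{2k}$. Both sides are then of order $n^\beta$. By~\eqref{eq:levels}, either $e\gtrsim n^\beta$ or $|H_k|\le q^{2k+2}/2$. Assume the latter, and let $\phi(\xi)$ count the sites of $H_k$ with address $\xi$.

The chains $v,\mu v,\ldots,\mu^kv$ for $v\in H_k$ are disjoint, so all but $O(e)$ of them stay away from errors. For these, rules 1 and 3 show that $T_lv\in H_k$, and that its address is the image of the address of $v$ under the $l$th map. Since $T_l$ is injective, the sum of $|\phi(\xi)-\phi(\xi')|$ over the edges of the expander is $O(e)$. The support of $\phi$ covers at most half of the vertices. Applying expansion to its level sets gives $|H_k|=\sum\phi\lesssim e$. By~\eqref{eq:levels}, $e\gtrsim n^\beta$ in this case too.

\end{document}
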